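# Low-lying zeros of class group $L$-functions beyond support two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming GRH, we prove the Katz–Sarnak density conjecture for class group $L$-functions of imaginary quadratic fields for test functions with Fourier support in $(-5/2,5/2)$. The previous range, due to Fouvry and Iwaniec, was $(-4/3,4/3)$. It follows that at least $96\%$ of these $L$-functions are non-zero at the central point. The main new input is a bound for Kloosterman sums to square moduli, summed over primes.

## 1. Introduction

Let $\mathcal D$ be the set of squarefree $D>3$ with $D\equiv3\pmod 4$. Let $h_D$ be the class number of $\mathbb Q(\sqrt{-D})$, and let $\psi$ run over the characters of its class group. Each $L(s,\psi)$ has conductor $D$ and root number $+1$.

Throughout we assume **GRH**, meaning the Riemann hypothesis for Dirichlet $L$-functions and for cuspidal $L$-functions of $\mathrm{GL}_2/\mathbb Q$. This covers finite order Hecke characters of quadratic fields. For an even Schwartz function $\phi$ put
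$$\mathcal Z_\psi(\phi)=\sum_{L(1/2+i\gamma,\psi)=0}\phi\Big(\gamma\frac{\log X}{2\pi}\Big).$$
The density conjecture of Katz and Sarnak [KS] predicts that, for $D\asymp X$, these zeros have the symplectic density $1-\frac{\sin2\pi x}{2\pi x}$.

**Previous results.** Under GRH, Fouvry and Iwaniec [FI] proved this for $\operatorname{supp}\hat\phi\subset(-1,1)$ for individual $D$, and for $\operatorname{supp}\hat\phi\subset(-4/3,4/3)$ on average over $D$. I know of no later improvement. With the Fejér kernel, their range gives the non-vanishing proportion $55/64$. Unconditionally, Blomer [B] obtained a proportion $\gg\varphi(D)/D$.

To my knowledge, the widest range for any symplectic family over a number field has been $(-2,2)$, first reached by Özlük and Snyder [OS] for quadratic characters. The bound $2$ has been passed for a unitary family [DPR] and for large orthogonal families [BCL, CLM].

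**New results.**

**Theorem 1.** *Assume GRH. Let $\hat\phi$ be supported in $(-5/2,5/2)$, let $w\in C_c^\infty(0,\infty)$ be non-negative and non-zero, and let $\iota\in\{0,1\}$. Then*
$$\frac{\sum_{D\in\mathcal D}w(D/X)\,h_D^{\iota-1}\sum_\psi\mathcal Z_\psi(\phi)}{\sum_{D\in\mathcal D}w(D/X)\,h_D^{\iota}}=\int\phi(x)\Big(1-\frac{\sin2\pi x}{2\pi x}\Big)dx+O\Big(\frac{\log\log X}{\log X}\Big).$$

The case $\iota=0$ weights all fields equally, and $\iota=1$ weights all characters equally. The conjecture for unrestricted support remains open.

**Corollary 2.** *Assume GRH. Then $L(1/2,\psi)\ne0$ for a proportion at least $24/25-o(1)$ of the pairs $(D,\psi)$ with $D\in\mathcal D$, $D\le X$.*

Write $S_\eta(m,n;c)=\sum^*_{a\bmod c}\eta(a)e((ma+n\bar a)/c)$. The step beyond support $2$ rests on the following bound.

**Theorem 3.** *Assume GRH. Let $1\le c_0,H,Y\le P^{1/2}$ with $c_0$ an integer, let $\eta$ be a character mod $c_0$, let $n_0\in\{1,4\}$ and $|a_h|\le1$. Let $\mathcal V$ be smooth and supported in $[\frac12,2]^3$, with bounded derivatives. Put $C=c_0Y^2$ and $c_0^\sharp=c_0/\operatorname{rad}(c_0)$. Then*
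$$\Sigma:=\sum_{p,h,v}a_h\log p\,\frac{S_\eta(n_0p,h^2;c_0v^2)}{\sqrt{c_0}\,v}\,e\Big(\pm\frac{2h\sqrt{n_0p}}{c_0v^2}\Big)\mathcal V\Big(\frac pP,\frac hH,\frac vY\Big)$$
*satisfies*
$$\Sigma\ll P^\varepsilon\Big(c_0^\sharp P^{1/4}(H\sqrt P+C)(\sqrt Y+H)+H\sqrt{PC}\,Y^{1/3}\Big).$$

For $c_0=H=1$ and $Y=P^{1/4}$ this is $P^{7/8+\varepsilon}$. Applying GRH to each modulus separately gives only $P^{1+\varepsilon}$.

**Method.** We start from the idea behind Wang's computation of the murmurations of this family [W]. Fix $p$, use orthogonality to reach $4p=x^2+Dy^2$, and sum over $x$ instead of $D$. The main term is almost periodic in $p$, and Poisson summation in $y$ produces the symplectic constant $-\frac12$. Wang treats $p<X^{1.008}$, whereas we need $p$ up to $X^{5/2}$. (A similar count, with a similar secondary term, appears in [Ho].)

For $p>X^2$, the sum over $x$ produces Kloosterman sums to square moduli. We detect the squares by quadratic characters, using Zagier's $L$-series [Z], and absorb those characters into the nebentypus of the Kuznetsov formula, as in [BM, Dr]. We then use GRH on the spectral side, as in [BCL].

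**Conventions.** The letter $p$ denotes a prime, and $\varepsilon>0$ may change from line to line. For $\chi$ mod $c$ we put $\tau(\chi,n)=\sum^*_a\chi(a)e(an/c)$, and we use the standard bound $|\tau(\chi,n)|\le\sqrt{c\,(n,c)}$.

## 2. Spectral preliminaries

Let $\chi$ be a character mod $Q$ with $\chi(-1)=(-1)^\kappa$, where $\kappa\in\{0,1\}$. We write $\int dF$ for the sum and integral over orthonormal bases of the following forms on $\Gamma_0(Q)$ with nebentypus $\chi$:

* holomorphic cusp forms of weight $l\ge2$, $l\equiv\kappa\pmod 2$, for which we set $2it_F=l-1$;
* Maass cusp forms of weight $\kappa$, for which $|\Im t_F|\le7/64$ by Kim and Sarnak [K];
* Eisenstein series of weight $\kappa$, with measure $dt/4\pi$.

Let $\rho_F(n)$ be the Whittaker–Fourier coefficients at $\infty$, as in [Dr, §4.1]. Define $\nu_F(n)$ as $\sqrt n\rho_F(n)$ times $\Gamma(l)^{1/2}$ in the holomorphic case, and times $|\Gamma(\frac{1+\kappa}2+it_F)\Gamma(\frac{1+\kappa}2-it_F)|^{1/2}$ otherwise. We take Hecke eigenbases, so that $\nu_F(np)=\lambda_F(p)\nu_F(n)$ for $p\nmid nQ$.

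Let $V\in C_c^\infty(0,\infty)$ have Mellin transform $\tilde V$, and let $\xi$ be a character of modulus at most $P^{O(1)}$. GRH gives
$$\sum_p\xi(p)p^{it}V(p/P)\log p=1_{\xi\text{ principal}}\,P^{1+it}\tilde V(1+it)+O\big(P^{1/2+\varepsilon}(1+|t|)^\varepsilon\big).\tag{1}$$
For cuspidal $F$ and $Q\le P^{O(1)}$, the same sum with the extra factor $\overline{\lambda_F(p)}$ is $\ll P^{1/2+\varepsilon}(1+|t|+|t_F|)^\varepsilon$. Here prime squares are removed by the Rankin–Selberg bound, and higher powers by [K].

### The Kuznetsov formula

Put $\mathcal J_F=J_{l-1}$ for holomorphic $F$. Otherwise put, with $t=t_F$,
$$\mathcal J_F=\frac{J_{2it}-J_{-2it}}{\sinh\pi t}\quad(\kappa=0),\qquad \mathcal J_F=\frac{J_{2it}+J_{-2it}}{\cosh\pi t}\quad(\kappa=1).$$
For $\Phi\in C_c^\infty(0,\infty)$ let $\Phi^\flat(F)=\int\mathcal J_F(z)\Phi(z)\,dz/z$.

Suppose that $Q=rs$ with $(r,s)=1$, and that $\chi=\eta\bar\theta$ with $\eta$ mod $r$ and $\theta$ mod $s$. The Atkin–Lehner matrix $W=s^{-1/2}\left(\begin{smallmatrix}s\alpha&\beta\\ rs&s\end{smallmatrix}\right)$, where $s\alpha-r\beta=1$, carries our bases to orthonormal bases with nebentypus $\eta\theta$. The Kuznetsov formula [Dr, §4.1] for the cusps $\infty$ and $W\infty$ reads
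$$\sum_{\substack{r\mid c\\(c,s)=1}}\frac{\theta(c)}cS_\eta(m,\bar sn;c)\,\Phi\Big(\frac{4\pi\sqrt{mn}}{c\sqrt s}\Big)=\sqrt s\int\epsilon_F\,\overline{\nu_F(m)}\,\nu_{F|W}(n)\,\Phi^\flat(F)\,dF.\tag{2}$$
The constants $\epsilon_F$ are absolutely bounded and depend on $F$ only through its weight.

To check the left side, note that $\Gamma_0(Q)W$ consists of the matrices $\gamma W=s^{-1/2}\left(\begin{smallmatrix}sa&b\\ sc&sd\end{smallmatrix}\right)$ with $r\mid c$ and $sad-bc=1$. The lower right entry of $\gamma$ is congruent to $c\bar r$ mod $s$ and to $\overline{sa}$ mod $r$. So $\bar\chi(\gamma)$ is a constant times $\theta(c)\eta(a)$.

**Lemma 4.** *Let $\Phi(z)=e^{\pm iz}\Phi_1(z)$, where $\Phi_1$ is supported on $z\asymp Z$ and $(z\partial_z)^j\Phi_1\ll_jR^j$ with $R\ge1$. Put $T=R(1+\sqrt Z)$. Then for every $A$,*
$$\Phi^\flat(F)\ll_A RZ^{-1/2}(1+|t_F|/T)^{-A}.$$
*For Eisenstein series, $\Phi^\flat$ is holomorphic in $t$ and $\ll Z^{-1/2}$ in the strip $|\Im t|\le\frac14-\varepsilon$.*

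*Proof.* For Maass forms and Eisenstein series, the Mehler–Sonine formula writes $\mathcal J_F(z)$ as a fixed combination of the integrals $\int_0^\infty e^{\pm iz\cosh u}\cos(2tu)\,du$. By the second derivative test, the range $j\le u\le j+1$ contributes $\ll e^{2j|\Im t|}(ze^j)^{-1/2}$. Hence $\mathcal J_F(z)\ll z^{-1/2}$ in the strip.

For holomorphic forms, $J_{l-1}(z)\ll z^{-1/2}$ when $z\ge2l$, and $|J_{l-1}|\le1$ always. Hence $J_{l-1}(z)\ll z^{-1/2}(1+l/(1+\sqrt z))$.

The operator $\nabla=(z\partial_z)^2+z^2$ is symmetric for $dz/z$, and $\nabla\mathcal J_F=-4t_F^2\mathcal J_F$. Moreover
$$\nabla\Phi=e^{\pm iz}\big((z\partial_z)^2\Phi_1\pm iz(2z\partial_z\Phi_1+\Phi_1)\big).$$
So $\nabla^j\Phi\ll T^{2j}$, and repeated integration by parts gives the decay. ∎

We need the spectral large sieve with no loss in the conductor of $\chi$.

**Lemma 5.** *Let $k$ be an odd squarefree divisor of the conductor of $\chi$ with $(k,Q/k)=1$; the value $k=1$ is allowed. For $T,N\ge1$,*
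$$\int_{|t_F|\le T}\Big|\sum_{n\le N}a_n\nu_F(kn)\Big|^2dF\ll(QN)^\varepsilon T^2\Big(1+\frac NQ\Big)\|a\|_2^2.$$

*Proof.* Put $x=4\pi\sqrt{mn}/c$. The formulas of Petersson and of Bruggeman and Kuznetsov ([IK, Ch. 14, 16]; see [Br] for general weight) are
$$\sum_{F\text{ of weight }l}\overline{\nu_F(m)}\nu_F(n)=\frac{l-1}{4\pi}\Big(\delta_{mn}+2\pi i^{-l}\sum_{Q\mid c}\frac{S_\chi(m,n;c)}cJ_{l-1}(x)\Big)$$
and, over Maass forms and Eisenstein series,
$$\int\mathfrak h(t_F)\overline{\nu_F(m)}\nu_F(n)\,dF=C_1\delta_{mn}\int_{\mathbb R}\mathfrak h(t)\,t(\tanh\pi t)^{1-2\kappa}dt+C_2\sum_{Q\mid c}\frac{S_\chi(m,n;c)}c\int_{\mathbb R}\frac{J_{2it}(x)\mathfrak h(t)\,t\,dt}{e^{\pi t}+(-1)^\kappa e^{-\pi t}}.$$
Here $C_1,C_2$ depend only on $\kappa$. We take the admissible test function $\mathfrak h(t)=\frac{t^2+1/4}{t^2+1}e^{-t^2/T^2}$. It is non-negative on this spectrum, and $\gg1$ there for $|t|\le T$.

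For $Q\mid c$, the sum $S_\chi(km,kn;c)$ vanishes unless $kQ\mid c$, because a prime of $k$ dividing $c$ exactly once contributes a complete sum of a non-principal character. If $kQ\mid c$, it equals $kS_\chi(m,n;c/k)$. So both right sides are unchanged by $(m,n)\mapsto(km,kn)$.

Suppose first that $N\le Q$. The diagonal terms, with $l\le2T+1$, give $O(T^2\|a\|_2^2)$. By Cauchy–Schwarz and Parseval mod $c$, for $\Re z>0$,
$$\frac1c\Big|\sum_{m,n}\bar a_ma_nS_\chi(m,n;c)\,x^z\Big|\le(4\pi N/c)^{\Re z}\|a\|_2^2.\tag{3}$$
Move the last $t$-integral to $\Re(it)=3/4$, which crosses no pole, and expand every Bessel function in its power series. The coefficients decay factorially. By Stirling's formula and (3), all terms with $\Re z\ge3/2$ contribute $O(T\|a\|_2^2)$ in total.

Only the linear term of $J_1$ remains. For it we use (3) when $c\le Q^{10}$, and otherwise the Weil bound $S_\chi(m,n;c)\ll c^{1/2+\varepsilon}(m,n,c)^{1/2}Q^{1/2}$ of [Dr, §4.1]. This settles the case $N\le Q$.

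If $N>Q$, we follow Iwaniec and regard the forms as forms of level $2^jQ\in[N,2N)$. This multiplies inner products by the index, which is $O(N/Q)$. The first case and positivity finish the proof. ∎

**Lemma 6.** *The Eisenstein basis can be indexed by triples $(M,\chi_1,\chi_2)$, where $M\mid Q$, $\chi_1$ is a character mod $Q/M$, $\chi_2$ is a character mod $M$, and $\chi_1\bar\chi_2=\chi$. Put $g=(M,Q/M)$. Up to a unimodular factor depending only on $t,\kappa,Q,g$,*
$$\nu_F(n)=\Big(\frac{\pi g}{\varphi(g)Q}\Big)^{1/2}\frac1{L(1+2it,\chi_1\chi_2)}\sum_{n_1n_2=n}\chi_1(n_1)\frac{\tau(\chi_2,n_2)}{\sqrt M}\Big(\frac{n_2}{n_1M}\Big)^{it}.\tag{4}$$
*Moreover $F|W$ is a unimodular multiple, independent of $t$, of a basis element $(M^*,\chi_1^*,\chi_2^*)$ with $M^*=(M,r)\,s/(M,s)$. This element has the same $g$.*

*Proof.* There are $\varphi(g)$ cusps of denominator $M$, each of width $Q/(Mg)$. They correspond to the $\Gamma_0(Q)$-orbits of primitive rows $(Mc,d)$ with $(c,Q/M)=1$, and these orbits are classified by $cd$ mod $g$. The cusps are singular exactly when a pair $(\chi_1,\chi_2)$ exists. In that case there are $\varphi(g)$ pairs, differing by characters mod $g$. Hence the series
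$$\frac{(Mg/Q)^{1/2+it}}{2\sqrt{\varphi(g)}}\sum_{(c,d)=1}\frac{\chi_1(c)\chi_2(d)\,y^{1/2+it}}{|Mcz+d|^{1+2it}}\Big(\frac{|Mcz+d|}{Mcz+d}\Big)^\kappa,$$
defined by analytic continuation, arise from the Eisenstein series of these cusps by a constant unitary matrix. The usual Fourier expansion (see [Y]), with the Gauss sums left unevaluated, gives (4). In particular
$$\lambda_F(p)=\chi_1(p)p^{-it}+\bar\chi_2(p)p^{it}.$$

The matrix $W$ maps cusps of denominator $M$ to cusps of denominator $M^*$, so it also acts by a constant unitary matrix. It commutes with the Hecke operators at $p\nmid Q$ up to scalars. For fixed $M^*$, the eigenvalues, as functions of $p$ and $t$, determine the pair of characters. This proves the last claim. ∎

## 3. Proof of Theorem 3

We may assume that $P$ is large.

### Step 1. Detecting squares

Let $\Delta,\Delta'$ denote positive integers congruent to $0$ or $1$ mod $4$. Zagier's series is
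$$\mathcal L(z,\Delta)=\sum_{f^2\Delta'=\Delta}f^{1-2z}\sum_{n\ge1}\Big(\frac{\Delta'}n\Big)n^{-z}=\zeta(2z)\sum_{f^2\Delta'=\Delta}f\sum_{d\mid\Delta'}\mu(d)\sum_{k\ge1}\frac{\mu^2(k)\big(\frac{\Delta'}k\big)}{(kd^2f^2)^z}.$$
By [Z, Prop. 3], $\Lambda(z)=(\Delta/\pi)^{z/2}\Gamma(z/2)\mathcal L(z,\Delta)$ satisfies $\Lambda(z)=\Lambda(1-z)$. It is entire unless $\Delta$ is a square. In that case its only poles are simple ones at $0$ and $1$, and the residue at $1$ is $\sqrt\Delta$. Moving the contour to $\Re z=-1$ therefore gives
$$\frac1{2\pi i}\int_{(2)}(2z-1)\Lambda(z)\,dz=\sqrt\Delta\,1_{\Delta=\square}.$$
In other words,
$$1_{\Delta=\square}=\frac1{\sqrt\Delta}\sum_{f^2\Delta'=\Delta}f\sum_{d\mid\Delta'}\mu(d)\sum_k\mu^2(k)\Big(\frac{\Delta'}k\Big)U\Big(\frac{kd^2f^2}{\sqrt\Delta}\Big),\tag{5}$$
where
$$U(x)=\frac1{2\pi i}\int_{(2)}(2z-1)\zeta(2z)\pi^{-z/2}\Gamma(z/2)x^{-z}dz.$$
Since $(2z-1)\zeta(2z)$ is entire, $x^jU^{(j)}(x)\ll x^{-A}$ for every fixed $A>0$, small or large.

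In $\Sigma$, replace $v^2$ by $\Delta$ and insert (5). We may restrict to $kd^2f^2\le K:=P^\varepsilon Y$. We treat the two classes of $\Delta'$ separately.

* If $4\mid\Delta'$, then $k$ is odd. Put $j=1$ and $d'=[d,4]$.
* If $\Delta'\equiv1\pmod4$, detect this condition by the two characters mod $4$. Put $j=8$ and $d'=d$, and rename the odd part of $k$ as $k$.

In both cases $\Delta'=d'm$ is weighted by a character $\xi$ mod $jk$ whose conductor is divisible by $k$. We may assume $(d',jk)=1$, since otherwise the weight vanishes.

Put $z=4\pi h\sqrt{n_0p}/(c_0\Delta)$, so that $z\asymp Z:=H\sqrt P/C$. Insert redundant smooth cutoffs in $p/P$ and $z/Z$, and apply Mellin inversion to the weight $\mathcal V\cdot U$. We may truncate at height $P^\varepsilon$, and a power of $\Delta$ is a product of powers of $p$, $h$ and $z$. Thus
$$\Sigma\ll1+P^\varepsilon\sqrt{c_0}\sum_{kd^2f^2\le K}f\,\sup|\mathcal T|,\tag{6}$$
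where, with $u=c_0f^2d'$,
$$\mathcal T=\sum_{m\ge1}\frac{\xi(m)}{um}\sum_{h\le2H}a_h\sum_pp^{it_0}V\Big(\frac pP\Big)\log p\;S_\eta(n_0p,h^2;um)\,\Phi\Big(\frac{4\pi h\sqrt{n_0p}}{um}\Big).$$
Here $V$ is fixed. The supremum is over the choices of $j,d',\xi$, over $|a_h|\le1$ and $|t_0|\le P^\varepsilon$, and over $\Phi$ as in Lemma 4 with $R=P^\varepsilon$.

### Step 2. Applying the Kuznetsov formula

Write $u=br$ with $b=(u,(jk)^\infty)$, and factor $\eta=\eta_b\eta_r$ accordingly. Put
$$k_1=(k,b),\qquad k_0=k/k_1,\qquad s=jk_0b^2,\qquad Q=rs,\qquad m_0=jk_0n_0,\qquad c=rm.$$
Then $(r,s)=1$, and $\xi(m)=\bar\xi(r)\xi(c)$ is non-zero exactly when $(c,s)=1$. No prime $p\asymp P$ divides $Qm_0$. Twisted multiplicativity and a change of variable give
$$S_\eta(n_0p,h^2;bc)=\eta_b(c\bar p)\,\eta_r(bjk_0)\,S_{\eta_b}(n_0,h^2p\bar c^2;b)\,S_{\eta_r}(m_0p,\bar sh^2;c).$$
For units $x$ mod $b$ we have
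$$\frac1bS_{\eta_b}(n_0,h^2x;b)=\frac1{\varphi(b)}\sum_{\varrho\bmod b}\beta_\varrho(h)\varrho(x),\qquad\beta_\varrho(h)=\frac{\tau(\eta_b\bar\varrho,n_0)\,\tau(\bar\varrho,h^2)}b.$$
The first Gauss sum is at most $2\sqrt b$. Orthogonality applied to the second gives
$$\frac1{\varphi(b)}\sum_\varrho|\beta_\varrho(h)|^2\le4.\tag{7}$$

Apply (2) with $\eta_r$ and $\theta=\xi\eta_b\bar\varrho^2$. We obtain
$$|\mathcal T|\le\frac{\sqrt s}{\varphi(b)}\sum_\varrho\Big|\int\epsilon_F\Phi^\flat(F)\,\overline{\nu_F(m_0)}\,\mathcal P(F)\sum_{h\le2H}a_h\beta_\varrho(h)\nu_{F|W}(h^2)\,dF\Big|,\tag{8}$$
where
$$\mathcal P(F)=\sum_p\varrho\bar\eta_b(p)\,\overline{\lambda_F(p)}\,p^{it_0}V(p/P)\log p.$$
The nebentypus $\eta_r\bar\theta$ is ramified at every prime of $k_0$, and $(k_0,Q/k_0)=1$.

By GRH, $\mathcal P(F)\ll P^{1/2+\varepsilon}(1+|t_F|)^\varepsilon$, apart from the main terms in (1) for certain Eisenstein series. We call these the polar terms.

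### Step 3. The non-polar terms

Use Lemma 4 and Cauchy–Schwarz. Apply Lemma 5 with $k=k_0$ and $N=32$ to $\nu_F(m_0)$, and with $k=1$ and $N=4H^2$ to the sum over $h$. With (7), the contribution to (8) is
$$\ll P^\varepsilon\sqrt{sP}\,\frac{1+Z}{\sqrt Z}\,\sqrt H\Big(1+\frac H{\sqrt Q}\Big)\ll P^\varepsilon\,\frac{P^{1/4}(H\sqrt P+C)}{\sqrt{c_0}\,Y}\,(\sqrt s+H).$$

In (6) we have $\sum f\ll K\log 2K$. To bound $\sum f\sqrt s$, write $f=f_1f_2$ with $f_1=(f,(2k_1)^\infty)$. For each $k_1$ there are $O(P^\varepsilon)$ choices of $f_1$. Since $(d',jk)=1$, we have $b\le2c_0^\sharp(c_0,k_1)f_1^2$. Summing first over $k_0\le K/(k_1d^2f^2)$ gives
$$\sum f\sqrt s\ll c_0^\sharp K^{3/2}\sum_{k_1\le K}\frac{(c_0,k_1)}{k_1^{3/2}}\sum_{f_1,f_2,d}\frac1{f_2^2d^3}\ll P^\varepsilon c_0^\sharp Y^{3/2}.$$
This yields the first term in Theorem 3.

### Step 4. The polar terms

For an Eisenstein series, $\overline{\lambda_F(p)}=\bar\chi_1(p)p^{it}+\chi_2(p)p^{-it}$. A polar term $P^{1+it_0\pm it}\tilde V(1+it_0\pm it)$ occurs with the upper sign if $\varrho\bar\eta_b\bar\chi_1$ is principal, and with the lower sign if $\varrho\bar\eta_b\chi_2$ is principal. For each $\varrho$, $M$ and sign, at most one pair $(\chi_1,\chi_2)$ qualifies.

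Expand both coefficients in (8) by (4), writing $m_0=n_1n_2$ and $h^2=n_1^*n_2^*$. The unspecified unimodular factors cancel. Each term has the $t$-integral
$$\int_{\mathbb R}\frac{B^{\pm it}\,\tilde V(1+it_0\pm it)\,\Phi^\flat(t)}{L(1-2it,\overline{\chi_1\chi_2})\,L(1+2it,\chi_1^*\chi_2^*)}\,dt,\qquad B=P\Big(\frac{n_1Mn_2^*}{n_2M^*n_1^*}\Big)^{\pm1}.\tag{9}$$
Note that $M/M^*=(M,s)^2/s$.

* With the upper sign, $\chi_1$ is unramified at the primes of $k_0$, so $\chi_2$ is ramified at all of them. Hence $k_0\mid M$, and $\tau(\chi_2,n_2)\ne0$ forces $k_0\mid n_1$.
* With the lower sign, $\chi_1$ is ramified at all primes of $k_0$. Hence $(k_0,M)=1$, and $\chi_1(n_1)\ne0$ forces $k_0\mid n_2$.

In both cases $(n_1/n_2)^{\pm1}\gg k_0$, $(M/M^*)^{\pm1}\ge k_0^2/s$ and $(n_2,M)\le32$. Therefore
$$B\gg\frac{Pk_0^3}{sH^2},\qquad\frac{|\tau(\chi_2,n_2)\,\tau(\chi_2^*,n_2^*)|}{\sqrt{MM^*}}\ll(h^2,Q)^{1/2}\le(h,Q).$$

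Move the contour in (9) to $\Re(\pm it)=-\frac14+\varepsilon$. By GRH, the reciprocal $L$-functions are holomorphic and $\ll(Q(1+|t|))^\varepsilon$ in the region crossed. By Lemma 4, (9) is $\ll P^\varepsilon Z^{-1/2}B^{-1/4}$. Using (7) and $\sum_{h\le2H}(h,Q)\ll P^\varepsilon H$, the polar contribution to (8) is
$$\ll P^\varepsilon\frac{\sqrt s}Q\cdot\frac{PH}{\sqrt Z}\Big(\frac{sH^2}{Pk_0^3}\Big)^{1/4}\ll P^\varepsilon\frac{H\sqrt{PC}}{k_0r\sqrt b}.$$

Since $c_0f^2d'=br$ and $f_2^2d'\mid r$, we have
$$\frac{\sqrt{c_0}\,f}{k_0r\sqrt b}\le\frac1{k_0f_2d}.$$
So the sums over $k_0,f_1,f_2,d$ in (6) cost $P^\varepsilon$. Finally, $k_1/(k_1,c_0)$ divides $f$, so its cube is at most $k_1f^2\le K$. Hence there are $O(P^\varepsilon Y^{1/3})$ choices of $k_1$. This yields the second term in Theorem 3. ∎

## 4. The equation $4p=x^2+Dy^2$ with a periodic weight

Let $r_D(p)=\#\{(x,y)\in\mathbb Z\times\mathbb Z_{>0}:x^2+Dy^2=4p\}$. From now on $V$ is supported in $[\frac12,2]$ and has bounded derivatives.

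Let $\omega$ be a function on $\mathbb Z$ of even period $q\le X^{1/100}$, with $|\omega|\le1$ and mean $\langle\omega\rangle$. With $\mathbb E$ denoting an average, define
$$\delta(y)=\frac{4q}{\varphi(q)}\;\mathop{\mathbb E}_{x,D\bmod4q}\ \omega(D)\,1_{(x^2+Dy^2,\,4q)=4}.\tag{10}$$

**Proposition 7.** *Let $X\ll P\le X^{5/2}$ and $N=\sqrt{P/X}$. There is a number $B_\omega$, independent of $P$ and $V$, such that*
$$\Psi:=\sum_D\omega(D)w\Big(\frac DX\Big)\sum_pr_D(p)V\Big(\frac pP\Big)\log p=B_\omega P\tilde V(1)-\frac{\langle\omega\rangle}2X\sqrt P\,\tilde V(\tfrac12)\int w+\mathcal E,$$
*where*
$$\mathcal E\ll X\sqrt P\,q^\varepsilon\|\delta\|_\infty(q/N)^{1/4}+q^4X^\varepsilon\big(\sqrt{XP}+PX^{-1/4}\big).$$

*Proof.* **Poisson summation in $x$.** Put $\hat\omega(a)=\mathbb E_D\,\omega(D)e(-aD/q)$. Then
$$1_{y^2\mid m}\,\omega\Big(\frac m{y^2}\Big)=\frac1{y^2}\sum_{a\bmod qy^2}\hat\omega(a)e\Big(\frac{am}{qy^2}\Big)=\frac1{y^2}\sum_{gc=qy^2}\ \sideset{}{^*}\sum_{a\bmod c}\hat\omega(ga)e\Big(\frac{am}c\Big).\tag{11}$$
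Take $m=4p-x^2$ and apply Poisson summation in $x$ mod $c$. This gives
$$\Psi=\sum_p\frac{X\log p}{2\sqrt p}V\Big(\frac pP\Big)\sum_{y\ge1}\sum_{gc=qy^2}\sum_{h\in\mathbb Z}\frac{\mathfrak S(p,h)}c\,I\Big(\frac{Xy^2}{4p},\frac{4\pi|h|\sqrt p}c\Big),\tag{12}$$
where
$$\mathfrak S(n,h)=\sideset{}{^*}\sum_{a\bmod c}\hat\omega(ga)\,e\Big(\frac{4na}c\Big)G(a,h),\qquad G(a,h)=\sum_{x\bmod c}e\Big(\frac{hx-ax^2}c\Big),$$
$$I(\lambda,z)=\frac1\lambda\int w\Big(\frac{1-u^2}\lambda\Big)\cos(zu)\,du.$$

Choose a smooth $\beta$ with $\beta(u)+\beta(-u)=1$ and $\beta(u)=0$ for $u\le-\frac12$. Substituting $u=1-\lambda t$ gives
$$I(\lambda,z)=\sum_\pm e^{\pm iz}I_\pm(\lambda,\lambda z),\qquad I_\pm(\lambda,\zeta)=\int\beta(1-\lambda t)\,w(t(2-\lambda t))\,e^{\mp i\zeta t}dt.\tag{13}$$
On the support, $t\asymp1$ and $\lambda\ll1$. So $I_\pm$ is smooth for $\lambda\ge0$ and vanishes for large $\lambda$. All its derivatives decay rapidly in $\zeta$, and $I(0,0)=\int w$. In particular $y\ll N$ in (12).

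**The exponential sums.** Fix $g$, and let $y_0\ge1$ be minimal with $g\mid qy_0^2$. Then $y=y_0v$ and $c=c_0v^2$, where $c_0=qy_0^2/g$ equals $q/(q,g)$ times a squarefree divisor of $y_0$. For even $v$, replace $(c_0,v)$ by $(4c_0,v/2)$. So either $v$ is odd or $4\mid c_0$. In all cases $c_0\ll qN$ and $c_0^\sharp\le4q$.

With $\epsilon_d=1,i$ for $d\equiv1,3\pmod 4$, the classical evaluations are
$$G(a,h)=\begin{cases}\epsilon_c\big(\frac{-a}c\big)\sqrt c\;e(\overline{4a}h^2/c),&c\text{ odd},\\[2pt] 1_{2\nmid h}\,2\epsilon_{c_1}\big(\frac{-2a}{c_1}\big)\sqrt{c_1}\;e(\overline{8a}h^2/c_1),&c=2c_1,\ c_1\text{ odd},\\[2pt] 1_{2\mid h}\,(1-i)\epsilon_a\big(\frac ca\big)\sqrt c\;e(\bar a(h/2)^2/c),&4\mid c.\end{cases}$$
On units $a$, the symbols and the factors $\epsilon$ do not depend on $v$. Also $\hat\omega(ga)$ is a combination of at most $q$ characters mod $q/(q,g)$, with coefficients at most $1$. In the first two cases, substitute $a\mapsto\bar4a$ modulo the odd part of $c$. For odd $n$ we obtain
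$$\mathfrak S(n,h)=1_{h\in\mathcal H}\,\sqrt c\sum_{\eta\bmod c_0}\gamma_\eta\,S_\eta(n_0n,h^2/n_0;c),\qquad\sum_\eta|\gamma_\eta|\ll q.\tag{14}$$
The $\gamma_\eta$ are independent of $n,h,v$. In the three cases $(\mathcal H,n_0)$ is $(\mathbb Z,1)$, $(2\mathbb Z+1,1)$ and $(2\mathbb Z,4)$ respectively.

**The terms $h\ne0$.** In (12) we have $\lambda z=\pi Xg|h|/(q\sqrt p)$. So we may restrict to $g|h|\le qX^{\varepsilon-1}\sqrt P$. Insert (13) and (14). Write a sum over odd $v$ as the sum over all $v$ minus the sum over even $v$; the latter has the same shape with $4c_0$ in place of $c_0$.

After smooth dyadic partitions of $v$ and $|h|/\sqrt{n_0}$, Theorem 3 applies with
$$Y\ll N,\qquad H\ll qX^{\varepsilon-1}\sqrt P,\qquad H\sqrt P+C\ll qX^\varepsilon N^2/g.$$
Summing over $g$, the terms $h\ne0$ contribute
$$\ll q^4X^\varepsilon\frac{XN^2}{\sqrt P}\Big(P^{1/4}N^{1/2}+\frac{P^{3/4}}X+N^{4/3}\Big)=q^4X^\varepsilon\Big(\frac P{X^{1/4}}+\frac{P^{5/4}}X+\frac{P^{7/6}}{X^{2/3}}\Big).$$
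The first term dominates for $P\le X^{5/2}$.

**The term $h=0$.** For $(n,qy)=1$ put $\sigma_y(n)=\sum_{gc=qy^2}\mathfrak S(n,0)/c$. We have $S_\eta(n_0n,0;c)=\bar\eta(n)S_\eta(n_0,0;c)$ and $|S_\eta(n_0,0;c)|\le2\sqrt c$. So by (14), $\sigma_y$ is a combination of Dirichlet characters whose coefficients have absolute sum $\ll qX^\varepsilon$. By (1) we may replace $\sigma_y(p)$ by its mean over reduced classes, at a total cost
$$\ll qX^{1+\varepsilon}N=qX^\varepsilon\sqrt{XP}.$$

By (11), $\sigma_y(n)$ is $y^2$ times the mean over $x$ of $1_{y^2\mid4n-x^2}\,\omega((4n-x^2)/y^2)$. Put $R=qy^2$ and parametrize by $4n\equiv x^2+Dy^2\pmod{4R}$. The mean of $\sigma_y$ becomes
$$\frac{4R}{\varphi(R)}\mathop{\mathbb E}_{x\bmod 4R,\ D\bmod 4q}\omega(D)\,1_{(x^2+Dy^2,\,4R)=4}.$$
This equals $\delta(y)$, because each prime dividing $y$ but not $q$ contributes the factor $1$.

From (10), $\delta(0)=2\langle\omega\rangle$. Scaling $(x,y)$ by a unit shows that $\delta(y)$ depends only on $(y,4q)$. So we may write
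$$\delta(y)=\sum_{d\mid(y,4q)}\delta'(d),\qquad\sum_d\delta'(d)=2\langle\omega\rangle,\qquad\sum_d|\delta'(d)|\ll q^\varepsilon\|\delta\|_\infty.$$
The function $\Theta(u)=I(u^2,0)$ is even, smooth and compactly supported. With $N_p=2\sqrt{p/X}$, Poisson summation gives
$$\sum_{y\ge1,\ d\mid y}\Theta\Big(\frac y{N_p}\Big)=\frac{N_p}d\int_0^\infty\Theta-\frac12\int w+O\Big(\min\Big(1,\frac dN\Big)\Big).$$
Multiply by $\delta'(d)$, sum over $d$, and then sum over $p$ using (1). This proves the proposition, with $B_\omega=\sqrt X\sum_d\delta'(d)d^{-1}\int_0^\infty\Theta$. ∎

## 5. Proof of Theorem 1

Put $L=\log X$. Fix $1<\sigma<\sigma'<5/2$ with $\operatorname{supp}\hat\phi\subset(-\sigma,\sigma)$. Use the class number formula and replace $w(x)$ by $x^{\iota/2}w(x)$. We must then average $h_D^{-1}\sum_\psi\mathcal Z_\psi(\phi)$ against the weight $\Omega(D)w(D/X)$, where
$$\Omega(D)=1_{D\in\mathcal D}\,L(1,\chi_{-D})^\iota.$$
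Classically, the total mass $\mathcal M=\sum_D\Omega(D)w(D/X)$ satisfies $\mathcal M\asymp X$.

### The explicit formula

By orthogonality, only principal prime power ideals survive when the explicit formula is averaged over $\psi$. As in [FI], this gives
$$\frac1{h_D}\sum_\psi\mathcal Z_\psi(\phi)=\hat\phi(0)-\frac{\phi(0)}2-\frac2L\mathcal R_D+O\Big(\frac{\log L}L\Big),\tag{15}$$
where
$$\mathcal R_D=\sum_p\frac{r_D(p)\log p}{\sqrt p}\hat\phi\Big(\frac{\log p}L\Big)-\frac1{h_D}\int_0^\infty\hat\phi\Big(\frac{\log x}L\Big)\frac{dx}{\sqrt x}.$$
Indeed, $r_D(p)$ counts the principal ideals of norm $p$, and the integral comes from the pole at $\psi=1$. The other terms of the prime sum are as follows.

* Inert primes give $\sum_{p\text{ inert}}\frac{2\log p}p\hat\phi(\frac{2\log p}L)=\frac L4\phi(0)+O(\log L)$, by GRH.
* Squares of ramified primes give $O(\log L)$, and norms $p^j$ with $j\ge3$ give $O(1)$.
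* If $\mathfrak p$ is split and $\mathfrak p^2$ is principal, then $p\ge\sqrt D/2$, and $\mathfrak p$ lies in one of $O(D^\varepsilon)$ classes by genus theory. A class contains $O(x/\sqrt D+\sqrt x)$ ideals of norm at most $x$. So these terms give $O(X^{-1/4+\varepsilon})$.

### Reduction to periodic weights

For any $D\equiv3\pmod4$ with $D\asymp X$, squarefree or not, let $h_D$ be the class number of the order of discriminant $-D$. For $p\nmid D$, $r_D(p)$ counts the principal ideals of norm $p$ in this order. So GRH for its ring class characters gives
$$E_D(P,V):=\sum_pr_D(p)V(p/P)\log p-\frac{P\tilde V(1)}{h_D}\ll X^\varepsilon\sqrt P\qquad(X\ll P\le X^3).\tag{16}$$
Because (16) also holds for non-squarefree $D$, a very short sieve will suffice.

Put $E(P,V)=\sum_D\Omega(D)w(D/X)E_D(P,V)$ and $A=X^{(5/2-\sigma')/1000}$. Define
$$\Omega_A=\sum_{a\le A}\ \sum_{\ell\le A^\iota}\frac{\mu(a)}\ell\,\omega_{a,\ell},\qquad\omega_{a,\ell}(D)=1_{D\equiv3\,(4)}\,1_{a^2\mid D}\Big(\frac{-D}\ell\Big).$$
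For $D\in\mathcal D$, GRH gives $L(1,\chi_{-D})=\sum_{\ell\le A}\chi_{-D}(\ell)/\ell+O(X^\varepsilon A^{-1/2})$. Truncating $\mu^2(D)=\sum_{a^2\mid D}\mu(a)$ as well, we get
$$\sum_{D\asymp X}|\Omega(D)-\Omega_A(D)|\ll X^{1+\varepsilon}A^{-1/2}.\tag{17}$$
In particular,
$$\mathcal M=X\int w\cdot\sum_{a,\ell}\frac{\mu(a)}\ell\langle\omega_{a,\ell}\rangle+O(XA^{-1/3}).$$

We apply Proposition 7 to $\omega_{a,\ell}$, with $q=8a^2\ell$. This weight vanishes unless $(a,2\ell)=1$. Let $\ell_1$ be the product of the odd primes dividing $\ell$ to an odd power.

The average in (10) factors over primes. The primes of $a$ contribute at most $a^{-2}$. A prime $\varpi\mid\ell_1$ contributes at most $1/\varpi$, since $(\frac{-D}\varpi)$ has mean zero and the excluded set $\varpi\mid x^2+Dy^2$ has density $1/\varpi$. Hence $\|\delta\|_\infty\ll q^\varepsilon a^{-2}\ell_1^{-1}$, and
$$\sum_{a,\ell}\frac{q^{1/4+\varepsilon}\|\delta\|_\infty}\ell\ll\sum_aa^{-3/2+\varepsilon}\sum_\ell\ell^{-3/4+\varepsilon}\ell_1^{-1}\ll1.$$
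Also $\sum_{a,\ell}q^4/\ell\ll A^{13}$.

By (16), (17) and Proposition 7, for $X\ll P\le X^{\sigma'}$,
$$E(P,V)=\mathcal B\,P\tilde V(1)-\frac{\mathcal M}2\sqrt P\,\tilde V(\tfrac12)+O\Big(X\sqrt P\big((X/P)^{1/8}+A^{-1/3}\big)\Big),\tag{18}$$
where
$$\mathcal B=\sum_{a,\ell}\frac{\mu(a)}\ell B_{\omega_{a,\ell}}-\sum_{D\equiv3\,(4)}\frac{\Omega_A(D)w(D/X)}{h_D}$$
is independent of $P$ and $V$.

We do not need to evaluate $\mathcal B$. Take $P=X^{\sigma'}$ and a fixed non-zero $V\ge0$ in (18). By (16) the left side is $\ll X^{1+\varepsilon}\sqrt P$, so
$$\mathcal B\ll X^{1+\varepsilon-\sigma'/2}.$$
For $P\le2X^\sigma$, the first term of (18) is therefore smaller than $X\sqrt P$ by a power of $X$. So for some $\alpha>0$ and all $X\ll P\le2X^\sigma$,
$$\frac{E(P,V)}{\sqrt P}=-\frac{\mathcal M}2\tilde V(\tfrac12)+O\big(X(X/P)^{1/8}+X^{1-\alpha}\big).\tag{19}$$

If $P\le c_wX$ for a small enough constant $c_w$, then $r_D(p)=0$ throughout. Littlewood's bound $h_D\gg\sqrt D/\log\log D$, valid on GRH, then gives
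$$E(P,V)/\sqrt P\ll\sqrt{PX}\,\log L.\tag{20}$$

### Conclusion

Take a smooth partition of unity $\sum_{P\in2^{\mathbb Z}}V_0(x/P)=1$ with $V_0$ supported in $[\frac12,2]$. Put $V_P(u)=V_0(u)u^{-1/2}\hat\phi(\log(Pu)/L)$. Then $\mathcal R_D=\sum_PP^{-1/2}E_D(P,V_P)$. By (19) and (20),
$$\frac1{\mathcal M}\sum_D\Omega(D)w(D/X)\mathcal R_D=-\frac12\sum_{P>c_wX}\tilde V_P(\tfrac12)+O(\log L)=-\frac L2\int_1^\infty\hat\phi+O(\log L).$$
Inserting this in (15), the average in Theorem 1 equals
$$\hat\phi(0)-\frac12\int_{\mathbb R}\hat\phi+\int_1^\infty\hat\phi+O\Big(\frac{\log L}L\Big)=\hat\phi(0)-\frac12\int_{-1}^1\hat\phi+O\Big(\frac{\log L}L\Big).$$
By Plancherel's theorem, this is the assertion. ∎

### Proof of Corollary 2

The root number is $+1$, so a central zero has order at least two. For $\phi\ge0$, GRH therefore gives $\mathcal Z_\psi(\phi)\ge2\phi(0)\,1_{L(1/2,\psi)=0}$.

Take $\phi=\hat g^2$, where $g$ is smooth, real, even and supported in $(-5/4,5/4)$. Let $g$ tend in $L^2$ to the indicator of that interval. Then $\hat\phi(u)/\phi(0)$ tends uniformly to $\frac25(1-\frac25|u|)_+$, and so
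$$\frac1{2\phi(0)}\Big(\hat\phi(0)-\frac12\int_{-1}^1\hat\phi\Big)\longrightarrow\frac12\Big(\frac25-\frac8{25}\Big)=\frac1{25}.$$
Apply Theorem 1 with $\iota=1$ and with $w$ approximating the indicator of $(0,1]$. The passage to a sharp cutoff is justified by the classical asymptotic $\sum_{D\in\mathcal D,\,D\le X}h_D\sim cX^{3/2}$. ∎
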